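\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=30mm,bottom=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\nn}{\mathfrak n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}_c}
\newcommand{\dist}{\operatorname{dist}}

\title[An open set of oscillatory motions]{Universal dynamics and an open set of oscillatory motions in a restricted four-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Oscillatory motions of the three-body problem are conjectured to have measure zero. We show that the analogous statement is false for restricted problems with bounded primaries. We construct a bounded, collision-free, recurrent solution of the Newtonian three-body problem whose spatial restricted four-body problem has an open ball of orbits that are oscillatory in both time directions. This single model is also universal, without any rescaling: its flow maps approximate every compactly supported Hamiltonian diffeomorphism of that six-dimensional ball. The primaries are not periodic. They follow an orbit of a Sitnikov--Alekseev horseshoe, chosen so that their multipole moments focus and steer a ball of comets.
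\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Chazy's classification, the motion of a massless body is \emph{oscillatory} if $\limsup|q(t)|=\infty$ and $\liminf|q(t)|<\infty$. Arnold regarded the following as the fundamental question of celestial mechanics (see \cite{GK,GMPS}):
\begin{quote}
Do the oscillatory motions have positive Lebesgue measure?
\end{quote}
For the three-body problem, a conjecture that Alekseev \cite{Al81} attributes to Kolmogorov predicts that they do not. A second question about the possible complexity of gravitational motion was raised by Garrido and Mart\'in \cite{GM}: can one specific model exhibit universal dynamics? We exhibit a Newtonian model in which both answers are affirmative.

\begin{thm}\label{thm:intro}
There are three positive masses and a bounded, collision-free solution of their three-body problem with the following property. The phase space of a massless body moving in $\R^3$ under their attraction contains an embedded open six-dimensional ball $B$ such that:
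\begin{enumerate}
\item every orbit starting in $B$ at time $0$ is defined for all times and is oscillatory, both as $t\to+\infty$ and as $t\to-\infty$;
\item every compactly supported Hamiltonian diffeomorphism of $B$ is a $C^\infty$ limit of flow maps $\Phi^{t_j}|_B$, along times $t_j\to+\infty$ at which the state of the primaries converges to its initial value.
\end{enumerate}
\end{thm}

Newton's law is not modified, and $B$ can have arbitrarily large volume. On the other hand, the motion of the primaries is specially chosen and is not periodic. The theorem does not settle Kolmogorov's conjecture for the three-body problem, or for restricted problems with periodic primaries. It shows that boundedness and recurrence of the primaries do not even force oscillatory motions to have empty interior.

\subsection{Oscillatory motions.}
These motions were discovered by Sitnikov \cite{Sit}. Alekseev \cite{Al68} and Moser \cite{Mo} explained them through symbolic dynamics. They were later found in the planar circular restricted problem \cite{LS,GMS} and in the planar three-body problem \cite{GMPS}. As for their abundance, Gorodetski and Kaloshin \cite{GK} proved that they have maximal Hausdorff dimension for many parameters of two restricted problems; see also \cite{GMP}. All these orbits are located through hyperbolic structures of the oscillating body. We know of no earlier Newtonian model in which oscillatory motions were shown to have positive measure.

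\subsection{Universal dynamics.}
A map is universal if its renormalized iterates approximate every embedding of the ball in the relevant class \cite{BD,Tu}. Universal maps are generic in the conservative Newhouse domains \cite{GST}, and they occur in steady Euler flows \cite{BFP}. Garrido and Mart\'in \cite{GM} approximate every symplectic embedding of the disk by a renormalized Poincar\'e map of a circular restricted problem. The model depends on the embedding and on the precision, and the number of primaries is unbounded.

In Theorem~\ref{thm:intro} the three primaries and their motion are fixed, and the dimension is six. Any symplectic embedding of the closed unit ball in $\R^6$ extends to a compactly supported Hamiltonian diffeomorphism, which a homothety conjugates to one supported in $B$. Hence the rescaled flow maps of this one model approximate all such embeddings. Unlike in \cite{GM}, our maps are not the iterates of a single map, and we do not treat the analytic topology.

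\subsection{The primaries as a control.}
There are two obstacles to moving an open set of comets back and forth. The Keplerian shear spreads it along its orbit, and the fast motion of the primaries kicks its energy, which causes escape when the orbit is nearly parabolic.

We use ellipses with pericenter of order $n^4$ and semimajor axis $n^{34}$. The ball then passes the primaries as a long beam, and a slow modulation of their moments acts differently on its head and on its tail. This focuses the beam, as in a synchrotron. We choose the itinerary of the primaries so that their field is equivalent to the desired modulation up to an error smaller than any given power of $n$. The limit control system can realize every finite jet. This lets us change $n$ with summable distortion, and repair all accumulated distortion when $n$ is large.

Using a horseshoe to drive slow variables along individual orbits is a familiar idea \cite{GT,BG}. Our cancellation of fast terms is a noncommutative version of high-order sigma--delta modulation \cite{DD}. Control of ensembles by external inputs is studied in \cite{AS,KPS}, and open sets that drift to infinity in specially designed Gevrey systems appear in \cite{MS}.

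\subsection{Organization of the article.}
Section~\ref{sec:main} states three intermediate theorems and the main result. Section~\ref{sec:horse} constructs the horseshoe, and Section~\ref{sec:prog} shows how to program it. Sections~\ref{sec:limit} and~\ref{sec:blocks} solve the control problem for the massless body. Section~\ref{sec:end} assembles the motion. The classical results that we quote are stated in Appendix~\ref{app}.

\section{Main results}\label{sec:main}

\subsection{A horseshoe for the primaries}
Take masses $m_1=m_2=(1-\mu)/2$ and $m_3=\mu$, at the points
\[
Q_{1,2}=(\pm\xi/2,-\mu z),\qquad Q_3=(0,(1-\mu)z)
\]
of $\C\times\R=\R^3$. They solve the three-body problem when
\begin{equation}\label{eq:iso}
\ddot\xi=-(1-\mu)\frac{\xi}{|\xi|^3}-\mu\frac{\xi}{d^3},\qquad \ddot z=-\frac z{d^3},\qquad d^2=z^2+\frac{|\xi|^2}4 .
\end{equation}
We write $\lambda$ for a state of \eqref{eq:iso}, $\lambda_t$ for its orbit, and $R_a$ for the rotation by an angle $a$ about the vertical axis. Consider the harmonic polynomials
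\[
\begin{aligned}
Y_1&=2q_3^2-q_1^2-q_2^2,& Y_2+iY_3&=(q_1+iq_2)^2,\\
Y_4&=q_3(2q_3^2-3q_1^2-3q_2^2),\qquad& Y_5+iY_6&=q_3(q_1+iq_2)^2,
\end{aligned}
\]
and the moments $M_j=\sum_i m_iY_j(Q_i)$. Given a compact rotation invariant set $\Lambda$, let $\mathcal C$ be the algebra of H\"older functions on $\Lambda$ that have finitely many Fourier modes under rotations.

\begin{thm}\label{thm:horse}
There are arbitrarily small $\mu>0$ for which \eqref{eq:iso} has a compact collision-free set $\Lambda$, invariant under the flow and the rotations, with the following properties.
\begin{itemize}
\item[(H1)] There are $C,\beta>0$ such that, for all $\lambda,\lambda'\in\Lambda$ and $\alpha\in(0,1)$, one can find $\lambda''\in\Lambda$, $T\in[1,C/\alpha]$ and $|a|\le\alpha$ with
\[
\dist(\lambda''_{-t},\lambda_{-t})\le e^{-\beta t},\qquad \dist(\lambda''_{T+t},R_a\lambda'_t)\le e^{-\beta t}\qquad(t\ge0).
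\]
\item[(H2)] If $\varphi\in\mathcal C$ has zero mean for every invariant probability measure, then $\varphi$ is the derivative along the flow of some $\psi\in\mathcal C$.
\item[(H3)] The means of $(M_1,\dots,M_6)$ for the invariant probability measures on $\Lambda$ fill a neighborhood of $0\in\R^6$.
\end{itemize}
\end{thm}

By iterating (H1) we can \emph{glue} any sequence of orbit segments, into the future or, after rotating $\lambda''$, into the past. The successive corrections are geometrically summable. The resulting orbit follows a copy of each segment $(\lambda_t)_{0\le t\le T}$, rotated by at most the corresponding $\alpha$, with error
\begin{equation}\label{eq:glue}
\OO\big(e^{-\beta t}+e^{-\beta(T-t)}\big).
\end{equation}
Consecutive segments are separated by gaps of length $\OO(1/\alpha)$.

\subsection{The restricted four-body problem and its multipoles}
For $\lambda\in\Lambda$, the massless body has Hamiltonian
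\[
H_\lambda(t,q,p)=\frac{|p|^2}2-\sum_{i=1}^3\frac{m_i}{|q-Q_i(t)|}.
\]
Let $\Phi^t_\lambda$ be its flow from time $0$ to time $t$. Fix $\rho_0$ such that $|Q_i|\le\rho_0/2$ on $\Lambda$.

A \emph{multipole} of degree $l$ is a function $Y(q)/|q|^{2l+1}$, with $Y$ a homogeneous harmonic polynomial of degree $l$. The configuration is invariant under $R_\pi$ and has its center of mass at the origin. Hence, for $|q|\ge\rho_0$,
\begin{equation}\label{eq:multi}
H_\lambda=H_0+\sum_{j=1}^6M_j(\lambda_t)V_j+(\text{multipoles of degree}\ge4),\qquad H_0=\frac{|p|^2}2-\frac1{|q|}.
\end{equation}
Here $V_j$ is a nonzero multiple of the multipole of $Y_j$, and all coefficients belong to $\mathcal C$.

A function has \emph{weight} $m$ if $f(c^2q,p/c)=c^{-m}f(q,p)$ for $c>0$. Thus $H_0$ has weight $2$, a multipole of degree $l$ has weight $2l+2$, and the Poisson bracket of functions of weights $m,m'$ has weight $m+m'+1$. Let $\nn$ be the smallest Lie algebra that contains the multipoles of degree $\ge2$ and is stable under brackets with $H_0$. It is finite-dimensional in each weight. Its elements are polynomials in $p$ whose coefficients are sums of homogeneous functions of $q$ of degree $\le-3$. All brackets in $\R H_0\oplus\nn$ lie in $\nn_{\ge9}$, the part of weight at least $9$.

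For $K\ge9$, the quotient $\R H_0\oplus\nn/\nn_{>K}$ is a nilpotent Lie algebra. In its simply connected group, let $\mathcal N=\exp(\nn/\nn_{>K})$. Two curves $\HH(t),\HH'(t)\in H_0+\nn/\nn_{>K}$ are \emph{equivalent by the gauge} $c(t)\in\mathcal N$ if
\begin{equation}\label{eq:gauge}
\HH'=\operatorname{Ad}_c\HH+\dot cc^{-1}.
\end{equation}
For $c=\exp f$, and with the appropriate sign of the bracket, this is the truncated Lie series of the change of variables given by the time-one map of $f$.

\begin{thm}\label{thm:prog}
For every $K\ge9$ there are $X_0,\dots,X_6\in\nn_{\ge9}$, a number $u_*>0$ and a compact set $\mathcal K\subset\mathcal N$ with the following property. For every $T$ and every continuous $u\colon[0,T]\to\R^6$ with $|u|\le u_*$, there is $\lambda\in\Lambda$ such that \eqref{eq:multi} is equivalent on $[0,T]$, by a gauge with values in $\mathcal K$, to
\begin{equation}\label{eq:ideal}
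\HH_u=H_0+X_0+\sum_{j=1}^6u_j(t)(V_j+X_j).
\end{equation}
\end{thm}

The set $\mathcal K$ does not depend on $T$, so the errors do not accumulate up to weight $K$.

\subsection{Comet coordinates}
Let $E=H_0$, and let $s$ be the Keplerian time since pericenter. Let $G$ be the length of the angular momentum, $\Theta$ its vertical component, $g$ the argument of pericenter and $\vartheta$ the longitude of the node. Away from circular, horizontal and rectilinear orbits these are local coordinates for all values of $E$, and
\[
dp\wedge dq=dE\wedge ds+dG\wedge dg+d\Theta\wedge d\vartheta .
\]
Put $w=(g,G,\vartheta,\Theta)$. Let $\nu(w)$ be the unit normal to the orbit and $\mathbf e(w)$ the direction of the pericenter. Fix $w_0$ with $G=1$ and $\nu=(1,0,1)/\sqrt2$, and a small ball $\mathcal W$ around it.

For a large real number $n$, called the \emph{level}, set
\[
E_n=-\tfrac12n^{-34},\qquad P_n=2\pi n^{51},\qquad \Delta_n=\sqrt{6\pi}\,n^{50}.
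\]
Thus $P_n$ is the Kepler period at energy $E_n$. For $\zeta=(x,y,w)\in\R^2\times\mathcal W$, let $\kappa_n(\zeta)$ be the point with elements
\begin{equation}\label{eq:chart}
s=-\frac{P_n}2-\Delta_nx,\qquad E=E_n-\frac{n^2y}{\Delta_n},\qquad (g,n^2G,\vartheta,n^2\Theta).
\end{equation}
On bounded sets, $\kappa_n$ is a chart near apocenter that multiplies the symplectic form by $n^2$. Therefore
\[
\chi_n(Z)=\kappa_n(\zeta_0+Z/n),\qquad \zeta_0=(0,0,w_0),
\]
is a symplectic embedding of any given ball $B_b=\{|Z|<b\}\subset\R^6$ when $n$ is large.

\begin{defn}
A \emph{block} on $B_b$ from level $n$ to level $n'$ is an orbit segment $(\lambda_t)_{0\le t\le T}$ in $\Lambda$ during which the orbits starting in $\chi_n(B_b)$ stay in $|q|\ge n^3$. Its \emph{transfer map} is $\chi_{n'}^{-1}\circ\Phi^T_\lambda\circ\chi_n$.
\end{defn}

We write $\Ham$ for the group of compactly supported Hamiltonian diffeomorphisms.

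\begin{thm}\label{thm:blocks}
Fix $b>0$, $r\in\mathbb N$, $\delta>0$ and $F\in\Ham(\R^6)$. For all large $n$ there are blocks on $B_b$:
\begin{enumerate}
\item from level $n$ to each of the levels $2n$ and $n/2$, with transfer map within $1/n$ of the identity in $C^r$;
\item from level $n$ to itself, with transfer map within $\delta$ of $F$ in $C^r$.
\end{enumerate}
\end{thm}

Gluing these blocks gives the following result, which contains Theorem~\ref{thm:intro}.

\begin{thm}[Main Result]\label{thm:main}
Let $\Lambda$ be as in Theorem~\ref{thm:horse}, and let $b_0>0$. For $n_0$ large and $\chi=\chi_{n_0}$, there is $\lambda\in\Lambda$ such that:
\begin{enumerate}
\item all orbits of $H_\lambda$ starting in $\chi(B_{b_0})$ stay in $|q|\ge\rho_0$ and are oscillatory in both time directions;
\item for every $F\in\Ham(B_{b_0})$ there are times $t_j\to+\infty$, and also times $t_j\to-\infty$, such that $\lambda_{t_j}\to\lambda_0$ and $\chi^{-1}\circ\Phi^{t_j}_\lambda\circ\chi\to F$ in $C^\infty(\overline B_{b_0})$.
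\end{enumerate}
\end{thm}

In particular, the closure of each of these orbits contains the whole ball.

\section{A horseshoe with adjustable moments}\label{sec:horse}

Fix a small $e>0$, and restrict \eqref{eq:iso} to the level of its first integrals given by
\[
\xi\wedge\dot\xi=\sqrt{1-e^2},\qquad \frac{|\dot\xi|^2}2-\frac{1-\mu}{|\xi|}+4\mu h=-\frac12,\qquad\text{where } h=\frac{\dot z^2}2-\frac1d .
\]
For $|h|\le1$ and $\mu\ll e^2$, the osculating ellipse of the binary has eccentricity close to $e$. Let $\ell$ be its mean anomaly. Modulo rotations, the state is $(z,\dot z,\ell)$.

We solve the energy relation for the action conjugate to $\ell$ and take $\ell$ as time. This gives a Hamiltonian $\mathsf H(z,\dot z,\ell)=J(h)$, where $J=\id+\OO(\mu)$ and $|\xi|$ depends on $h$ only through $\mu h$. It is reversible under $(z,\dot z,\ell)\mapsto(z,-\dot z,-\ell)$. For $\mu=0$ it is the Sitnikov problem.

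Let $\mathcal P_\mu$ be the area preserving return map to $z=0$, with $(z,\dot z)$ and $(-z,-\dot z)$ identified. Let $P$ be the homoclinic point of Moser's Theorem~\ref{thm:moser}.

\subsection{Long excursions}
To make the mean of $M_1$ positive we need excursions of height at least of order $\mu^{-1/2}$, so persistence of a fixed compact horseshoe is not enough. Such orbits go back to \cite{Al68}. We prove the statement that we need.

\begin{lem}\label{lem:long}
There is a neighborhood $U'$ of $P$ such that, for all small $\mu>0$, the fixed points of $\mathcal P_\mu$ in $U'$ are hyperbolic and homoclinically related, and some of them have arbitrarily high excursions.
\end{lem}

\begin{proof}
For $|z|\ge1$, $|h|\le1$ and small $\mu$,
\[
\mathsf H_{\dot z\dot z}=1+\OO(\mu)>0,\qquad \mathsf H_{zz}=-(2z^2-|\xi|^2/4)d^{-5}+\OO(\mu|z|^{-3})<0 .
\]
Hence the form $\mathcal Q=\delta z\,\delta\dot z$ increases there along solutions of the variational equation, because $\mathcal Q'=\mathsf H_{\dot z\dot z}\delta\dot z^2-\mathsf H_{zz}\delta z^2$. Since $|\ddot z|\le z^{-2}$, the excursions that start near $P$ satisfy $|h|\le1$ throughout.

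Let $\mu=0$, and consider along the orbit of $P$ the solutions with $\mathcal Q\le0$ for all large times. They have $\delta z$ bounded and $\delta\dot z\to0$. The Wronskian of any two vanishes, so they lie on one line. This line is the tangent to the forward parabolic curve. Otherwise two parabolic orbits would satisfy $z_1>z_2\ge1$ and $\dot z_1>\dot z_2$ at some time. Then $\dot z_1-\dot z_2$ would increase forever, whereas both velocities tend to zero.

Choose disjoint thin closed cones $C^s,C^u$ around the tangents to the forward and backward parabolic curves at $P$. There is a large time $t_*$ at which all vectors outside $\operatorname{int}C^s$ have $\mathcal Q>0$. By reversibility we may assume that all vectors outside $\operatorname{int}C^u$ have $\mathcal Q<0$ at time $-t_*$. These two finite-time properties persist on a small disk $U$ around $P$, for small $\mu$.

Consequently, at every point of $U\cap\mathcal P_\mu^{-1}U$, however long its excursion, $D\mathcal P_\mu$ maps the complement of $C^s$ into $C^u$. Area preservation then gives uniform expansion in $C^u$, in a fixed adapted norm. The inverse map has the symmetric property. So the fixed points in $U$ are hyperbolic.

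Iterate a small unstable arc issuing from such a point, each time keeping only its initial part in $U$. It stays tangent to $C^u$ and grows. If it contains a point that does not return, then the return phase is unbounded on the part before that point, so the image leaves $U$. In either case the arc eventually reaches $\partial U$. The same holds for stable arcs. Hence the stable and unstable arcs of any two fixed points in a smaller disk $U'$ cross transversally.

For $\mu=0$, the symmetry line through $P$ contains in $U'$ a returning point and a point that escapes with positive speed. Both properties persist, since $\dot z>\sqrt{2/z}$ implies escape. Between these two points there is an interval on which the time needed to reach $\dot z=0$ is finite, continuous and unbounded. Whenever $\ell\in\pi\Z$ at that time, reversibility gives a fixed point. The durations of these excursions are unbounded, and therefore so are their heights.
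\end{proof}

\subsection{Precession of the binary}
Let $A=-i\sqrt{1-e^2}\,\dot\xi-(1-\mu)\xi/|\xi|$ be the Laplace vector of the binary, and let $\varpi=\arg A$. By \eqref{eq:iso},
\begin{equation}\label{eq:prec}
\dot\varpi=\mu\sqrt{1-e^2}\,\operatorname{Re}(\xi/A)\,d^{-3}.
\end{equation}
For $\mu=0$ we orient the binary so that $A=e$. For a periodic orbit $\gamma$ of the Sitnikov problem, put
\[
a(\gamma)=e^{-1}\sqrt{1-e^2}\int_\gamma\operatorname{Re}\xi\,d^{-3}\,dt .
\]

We first check that $\int\operatorname{Re}\xi\,d^{-3}dt\ne0$ along the orbit of $P$. The tails of such integrals are uniformly small on every excursion, because $\int_{|z|\ge L}d^{-3}dt\le L^{-1}\int|\ddot z|\,dt$. So, as $e\to0$, the integral tends to $\pm2\int_0^\infty k(t)\cos t\,dt$, where
\[
k=(z^2+1/4)^{-3/2},\qquad \dot z=\sqrt2\,(z^2+1/4)^{-1/4},\qquad z(0)=0 .
\]
Since $z\le2t$, we have $\int_0^{\pi/2}k\cos t\,dt\ge2^{3/2}\sin(1/4)>0.69$. Since $\dot z>1$ while $z\le3/2$, we have $z(\pi/2)\ge3/2$. As $k$ decreases, the rest of the integral is at most $2k(\pi/2)\le2(5/2)^{-3/2}<0.51$ in modulus. The limit is therefore nonzero, and we fix $e$ accordingly.

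Take Moser's horseshoe in $U'$ with two large symbols $N_0<N_1$. Let $\gamma_0$ be the periodic orbit all of whose excursions have symbol $N_0$. Let $\gamma_1$ be the one with symbol $N_1$ in $z>0$ and symbol $N_0$ in $z<0$. By the tail estimate, $a(\gamma_0)$ and $a(\gamma_1)$ are close to the same nonzero number, uniformly in $N_1$.

The mean of $\xi^2$ over a Kepler period is $5e^2/2$, and $z$ is concave on upper excursions. Integration by parts then shows that, as $N_1\to\infty$, the integrals over $\gamma_1$ of $\xi^2$, of $z\xi^2$ and of $2z^3+\frac34z|\xi|^2$ tend to infinity. We fix $N_1$ so that the last one is positive and
\begin{equation}\label{eq:ratio}
\frac1{|a(\gamma_1)|}\int_{\gamma_1}\varphi\,dt-\frac1{|a(\gamma_0)|}\int_{\gamma_0}\varphi\,dt\ne0\qquad\text{for }\varphi=\xi^2\text{ and }\varphi=z\xi^2 .
\end{equation}

This horseshoe persists for small $\mu$. Over one period of the continuation of $\gamma_0$, the configuration turns by an angle $\varpi_0=\mu a(\gamma_0)+o(\mu)$, which is continuous in $\mu$. We choose $\mu$ so that $\varpi_0/2\pi$ is badly approximable.

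\subsection{Proof of Theorem~\ref{thm:horse}}
The moments are
\[
\begin{aligned}
M_1&=(1-\mu)\big(2\mu z^2-\tfrac14|\xi|^2\big),& M_2+iM_3&=\tfrac14(1-\mu)\xi^2,\\
M_4&=\mu(1-\mu)\big(2(1-2\mu)z^3+\tfrac34z|\xi|^2\big),\quad& M_5+iM_6&=-\tfrac14\mu(1-\mu)z\xi^2 .
\end{aligned}
\]
For small $\mu$, the mean of $M_1$ on $\gamma_0$ is negative. By concavity, it is positive on a fixed point from Lemma~\ref{lem:long} whose excursion is high enough. This point is homoclinically related to the two-symbol horseshoe. So both lie in a hyperbolic set conjugate to a transitive subshift of finite type.

Let $\Lambda$ consist of all the solutions above this set, with every orientation and both signs of $z$. Since $\gamma_0$ is symmetric in $z$, the quotient of $\Lambda$ by rotations is still the suspension of a transitive subshift.

\emph{Proof of} (H1). Concatenate the past itinerary of $\lambda$, then $k$ periods of $\gamma_0$, then the future itinerary of $\lambda'$. We prolong the two itineraries by a bounded number of symbols and use connecting words of bounded length. This sequence has a lift that is backward asymptotic to $\lambda$. After a time shift of order $k$, the lift is forward asymptotic to $R_{a_k}\lambda'$. By hyperbolicity both convergences are exponential, and $a_k=k\varpi_0+\text{const}$ up to an error exponentially small in $k$. As $\varpi_0/2\pi$ is badly approximable, some $k$ of order $1/\alpha$ gives $|a_k|\le\alpha$ modulo $2\pi$.

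\emph{Proof of} (H2). We adapt Liv\v sic's argument \cite{Li}. Each Fourier mode of $\varphi$ has zero means, so we may assume $\varphi\circ R_a=e^{ima}\varphi$. On the invariant torus $\mathcal T$ above $\gamma_0$, the equation $\dot\psi=\varphi$ has a solution of mode $m$. For $m=0$ this is because the mean vanishes, and for $m\neq0$ it is because $e^{im\varpi_0}\ne1$.

If $\lambda$ is homoclinic to $\mathcal T$, with asymptotic points $\lambda^\pm\in\mathcal T$, put
\[
\psi^\pm(\lambda)=\psi(\lambda^\pm)-\int_0^{\pm\infty}\big(\varphi(\lambda_t)-\varphi(\lambda_t^\pm)\big)dt .
\]
Both functions have derivative $\varphi$. Suppose that $D=\psi^-(\lambda)-\psi^+(\lambda)\ne0$. Repeat the homoclinic word of $\lambda$ infinitely often, separating the copies by long runs of $\gamma_0$ of bounded lengths. Choose these lengths as above, so that every copy has nearly the orientation of $\lambda$. Each copy contributes nearly $D$ to the integral of $\varphi$, and the values of $\psi$ on $\mathcal T$ telescope. The integral grows linearly, which produces an invariant measure with nonzero mean. This contradiction shows that $\psi^+=\psi^-=:\psi$.

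Two nearby homoclinic points are joined, through homoclinic points, by short moves along a strong stable leaf, a strong unstable leaf, the flow and a rotation. The formulas for $\psi^+$ and $\psi^-$ give uniform H\"older bounds for the first two moves. For the other two we use $\dot\psi=\varphi$ and $\psi\circ R_a=e^{ima}\psi$. It follows first that $|\psi|$ is bounded, and then that $\psi$ is H\"older. Homoclinic points are dense, so $\psi$ extends to $\Lambda$.

\emph{Proof of} (H3). The set $\mathcal M$ of means is convex, and it is invariant under rotations and under $z\mapsto-z$. The components $M_1$, $(M_2,M_3)$, $M_4$ and $(M_5,M_6)$ carry pairwise inequivalent irreducible representations of this group. Only the first is trivial.

Each component has a nonzero mean for some measure. We have seen this for $M_1$, and for $M_4$ we use $\gamma_1$. For the other two, choose successive symbols so that the orbit follows $\gamma_1$ while $\cos2\varpi>0$, and $\gamma_0$ otherwise. By \eqref{eq:prec}, later choices alter $\varpi$ only by $\OO(\mu)$. Away from the switches, one period near $\gamma_i$ changes $\varpi$ by $\mu(a(\gamma_i)+o(1))$ and adds $e^{2i\varpi}(\int_{\gamma_i}\varphi+o(1))$ to the integral of $\varphi$. Hence every half turn of $\varpi$ adds $\mu^{-1}(D+o(1))$, where $D\neq0$ is the number in \eqref{eq:ratio}. For small $\mu$ this gives a nonzero mean.

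It follows that $\mathcal M$ spans $\R^6$. Suppose that a linear form is nonnegative on $\mathcal M$. Its average over the group is a multiple of the first coordinate, which takes both signs, so this average is zero. The form therefore vanishes on $\mathcal M$, and hence it is zero. By the separation theorem, $0\in\operatorname{int}\mathcal M$. \qed

\section{Programming the primaries to any order}\label{sec:prog}

Here we prove Theorem~\ref{thm:prog}. We work modulo $\nn_{>K}$.

\subsection{A normal form}
Call a function in $\mathcal C$ \emph{null} if all its invariant means vanish. By (H3), the null functions have a linear complement $\mathcal C'$ in $\mathcal C$ that contains $1,M_1,\dots,M_6$.

Suppose that the coefficients of weight less than $m$ belong to $\mathcal C'$. This holds in \eqref{eq:multi} for $m=9$. By (H2), the null part of the term of weight $m$ is $\dot\psi$, where $\psi$ has weight $m$ and coefficients in $\mathcal C$. The gauge $\exp(-\psi(\lambda_t))$ removes it. Otherwise it changes only higher weights, whose coefficients remain in $\mathcal C$. After finitely many steps, a bounded gauge brings the Hamiltonian to the form
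\begin{equation}\label{eq:nf}
H_0+X_0'+\sum_{j=1}^NM_j(\lambda_t)X_j' .
\end{equation}
Here $1,M_1,\dots,M_N\in\mathcal C'$ are linearly independent, $X_j'-V_j\in\nn_{\ge9}$ for $1\le j\le6$, and the other $X'_j$ belong to $\nn_{\ge9}$.

The convex set of means of $M=(M_1,\dots,M_N)$ has nonempty interior, and this interior projects onto $\operatorname{int}\mathcal M$. After subtracting constants from $M_7,\dots,M_N$ and changing $X'_0$, we may assume that it contains a ball $\{|v|\le v_*\}$.

\subsection{Approximation on one time window}
Let $\mathcal F$ be the free nilpotent Lie group of step $K$ with generators $e_0,\dots,e_N$. Consider
\begin{equation}\label{eq:free}
\frac{dg}{d\sigma}=\Big(e_0+\sum_{j=1}^Nv_j(\sigma)e_j\Big)g .
\end{equation}
The $e_0$-coordinate measures time. Let $\mathcal A$ be the set of points reached from the identity at time $1$, using piecewise constant controls with $|v|\le v_*$.

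By Theorem~\ref{thm:control}(1), an open set is reached in time less than $1/2$. From one of its points, continue until time $1$ with the constant control that cancels the coordinates along $e_1,\dots,e_N$. We obtain a point
\[
g_*=\exp(e_0+e_*),\qquad e_*\text{ a sum of brackets},
\]
which is interior to $\mathcal A$ within the hypersurface of time $1$.

The primaries supply the control $v(\sigma)=M(\lambda_{T_*\sigma})$, where $T_*$ is a large constant. We claim that, whatever the past is, gluing can make the increment of \eqref{eq:free} over the next unit interval approximate any given point of $\mathcal A$. Indeed, every value $|v|\le v_*$ is a convex combination of ergodic means. Subdivide the interval finely and glue, with a small fixed $\alpha$, typical segments for these measures, of lengths proportional to $T_*$. As $T_*\to\infty$ the gaps become negligible. In this way the primitive of $M(\lambda_{T_*\sigma})$ approximates uniformly that of the desired control. For bounded controls this implies approximation of the solutions. Since $\mathcal A$ is relatively compact, any given precision is achieved for all its points and all large $T_*$.

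\subsection{Feedback}
Extend $u$ by its final value. Let $g$ solve \eqref{eq:free} with $v(\sigma)=M(\lambda_{T_*\sigma})$, and let $\bar g$ solve
\[
\frac{d\bar g}{d\sigma}=\Big(e_0+e_*+\sum_{j=1}^6u_j(T_*\sigma)e_j\Big)\bar g ,
\]
both starting at the identity. Let $g_i$ and $\bar g_i$ be their increments over $[i,i+1]$. The error $c=g\bar g^{-1}$ has zero $e_0$-coordinate and satisfies
\[
c(i+1)=g_i\,c(i)\,\bar g_i^{-1}.
\]
If $u_*$ is small, then $\bar g_i$ is close to $g_*$. So there is a neighborhood $O$ of the identity such that $c(i)\in O$ implies $\bar g_ic(i)^{-1}\in\mathcal A$. We glue the next window so that $g_i$ approximates this point. Then $c(i+1)$ is close to the identity.

The gluings made from time $iT_*$ on also modify the past. They change $M(\lambda_t)$ by a total of $\OO(e^{-\beta'(iT_*-t)})$ for $t\le iT_*$, for some $\beta'>0$. Hence they change $g_{i-j}$ by $\OO(T_*^{-1}e^{-\beta'T_*(j-1)})$. The effect on $c(i)$ is conjugated by a product of $j$ bounded elements. By nilpotency, this amplifies it by at most $\OO(j^K)$. The total change of $c(i)$ is therefore $\OO(1/T_*)$.

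For $T_*$ large, induction gives $c(i)\in O$ for all $i$, and so $c$ is bounded independently of $T$. Now apply the homomorphism defined by $e_0\mapsto T_*(H_0+X_0')$ and $e_j\mapsto T_*X_j'$. It sends $e_*$ into $\nn_{\ge9}$, and it sends $c^{-1}$ to a bounded gauge that transforms \eqref{eq:nf} into a Hamiltonian of the form \eqref{eq:ideal}. \qed

\section{The limit control system}\label{sec:limit}

\subsection{Estimates along Kepler orbits}
At level $n$ we use the variables $(s,E,w)$, the true actions being $n^2G$ and $n^2\Theta$. Put $\langle s\rangle=n^6+|s|$.

\begin{lem}\label{lem:symbol}
Let $f$ be smooth on $q\neq0$ and of weight $m$. For $w\in\mathcal W$, $n^4|E|\le1/10$ and $|E|\langle s\rangle^{2/3}\le3/2$,
\[
|\partial_s^i\partial_E^j\partial_w^\gamma f|\le C_{ij\gamma}\langle s\rangle^{(2j-m)/3-i}.
\]
\end{lem}

\begin{proof}
Rescale lengths by $\langle s\rangle^{2/3}$. The time, energy and angular momentum become $s/\langle s\rangle$, $E\langle s\rangle^{2/3}$ and $n^2G\langle s\rangle^{-1/3}$. They range in a bounded set, and the eccentricity stays away from $0$. By Levi-Civita regularization, $(q,p)$ is a smooth function of these quantities and of the orientation wherever $q\neq0$, even at zero angular momentum. In the closure of our set, zero angular momentum occurs only at the times $\pm1$. These are not collision times, because the period, if there is one, is at least $2\pi\,3^{-3/2}>1$. The bounds follow by compactness and homogeneity.
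\end{proof}

On bounded sets of the charts $\kappa_n$ and $\chi_n$ we have $\langle s\rangle\asymp n^{51}$, and $|E|\langle s\rangle^{2/3}\to\pi^{2/3}/2<3/2$. There $|q|\asymp n^{34}$, and all derivatives of $q$ are $\OO(|q|)$. Consequently, in these charts and with all derivatives,
\begin{equation}\label{eq:apo}
H_\lambda-H_0=\OO(n^{-102}),\qquad f=\OO(n^{-102})\quad(f\in\nn).
\end{equation}
The Kepler flow translates $x$ by $-t/\Delta_n$, and $R_a$ translates $\vartheta$ by $a$. Hence, in every $C^r$ norm on a fixed ball,
\begin{equation}\label{eq:gap}
\chi_n^{-1}\Phi_\lambda^t\chi_n=\id+\OO(1/n)\quad(|t|\le n^3),\qquad \chi_n^{-1}R_a\chi_n=\id+\OO(1/n)\quad(a=\OO(n^{-2})).
\end{equation}

\subsection{One revolution}
Let $f_j(w)$ be the time integral of $V_j$ along the parabola with elements $w$. For $v\in C_c^\infty(\R,\R^6)$ define
\begin{equation}\label{eq:limit}
\mathcal L_v(x,y,w)=-\frac{y^2}2+\sum_{j=1}^6v_j(x)f_j(w).
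\end{equation}
On the interval $[0,P_n]$ we use in \eqref{eq:ideal} the control
\begin{equation}\label{eq:u}
u_j(t)=n^{-5}v_j\Big(\frac{t-P_n/2}{\Delta_n}\Big)\quad(j\le3),\qquad u_j(t)=n^{-1}v_j\Big(\frac{t-P_n/2}{\Delta_n}\Big)\quad(j\ge4).
\end{equation}
The next lemma is a controlled version of the Kepler map \cite{Pe}.

\begin{lem}\label{lem:pass}
Fix $K$ and put $\varepsilon=n^{-13}$. In the chart $\kappa_n$, the flow of $\HH_u$ from time $0$ to time $P_n$ is
\[
\id+\varepsilon\big(\mathcal X_v+o(1)\big)\qquad(n\to\infty),
\]
where $\mathcal X_v$ is the Hamiltonian vector field of $\mathcal L_v$. This holds in every $C^r$ norm on compact sets, uniformly for $v$ in bounded subsets of $C_c^\infty$.

At intermediate times, the derivatives of $(q,p)$ of order at most $r$ with respect to the initial point are $\OO(n^{N_r})$, with $N_r$ independent of $K$.
\end{lem}

\begin{proof}
Write $\HH_u=E+W(t,s,E,w)$, and let $\mathsf E$ denote the value of $\HH_u$. By Lemma~\ref{lem:symbol}, $\partial_EW=\OO(n^{-8})$ and
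\begin{equation}\label{eq:W}
|W|\le C\big(n^{-5}\langle s\rangle^{-2}+n^{-1}\langle s\rangle^{-8/3}+\langle s\rangle^{-3}\big).
\end{equation}
So we can solve $E=\mathsf E-\widetilde W(t,s,\mathsf E,w)$ within the domain of that lemma, and use $s$ as time. Put
\[
x=\frac{t-s-P_n/2}{\Delta_n},\qquad y=-\frac{\Delta_n}{n^2}(\mathsf E-E_n).
\]
Up to an exact form, the Poincar\'e--Cartan form is $n^2(y\,dx+G\,dg+\Theta\,d\vartheta)-\widetilde W\,ds$. Thus $(x,y,w)$ follows the Hamiltonian $n^{-2}\widetilde W$.

The argument of $v_j$ is now $x+s/\Delta_n$, and each $y$-derivative costs a factor $n^2\langle s\rangle^{2/3}/\Delta_n=\OO(n^{-14})$. Hence all $(x,y,w)$-derivatives of $\widetilde W$ satisfy \eqref{eq:W}. Those of $\widetilde W-W|_{E=\mathsf E}$ satisfy it with an extra factor $n^{-8}$.

In the time $\tilde s=s/n^6$ the Hamiltonian is $n^4\widetilde W$. Divided by $\varepsilon$, it is bounded with all its derivatives by $C(1+|\tilde s|)^{-2}$. For each $\tilde s$ it converges to $\sum_jv_j(x)V_j$, evaluated at time $\tilde s$ on the parabola $w$. By dominated convergence, the map from $s=-P_n/2$ to $s=P_n/2$ is the identity plus $\varepsilon$ times the Hamiltonian vector field of $\sum_jv_jf_j$, up to $o(\varepsilon)$.

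The times $t=0$ and $t=P_n$ correspond to $s=\mp P_n/2-\Delta_nx$. Within $\OO(\Delta_n)$ of these values we have $u=0$ and $W=\OO(P_n^{-3})$. So changing the endpoints, and replacing $\mathsf E$ by $E$, costs $\OO(\Delta_nP_n^{-3})=o(\varepsilon)$.

Finally, to return to the chart \eqref{eq:chart} we subtract from $s$ the period $P(E)=2\pi(-2E)^{-3/2}$. This adds to $x$ the quantity
\[
\frac{P(E)-P_n}{\Delta_n}=-\frac{6\pi n^{87}}{\Delta_n^2}\,(y+o(1))=-\varepsilon(y+o(1)),
\]
which is the contribution of $-y^2/2$.

The last assertion follows by solving $t=s+P_n/2+\Delta_nx$ for $s$, using $dt/ds=1+\OO(n^{-8})$, and applying Lemma~\ref{lem:symbol} to $q$ and $p$.
\end{proof}

\begin{lem}\label{lem:span}
If $\mathcal W$ is small, the six vectors $(f_j(w),df_j(w))$ span $\R^5$ at every $w\in\mathcal W$.
\end{lem}

\begin{proof}
Put $\mathbf e'=\nu\times\mathbf e$. On the parabola, $|q|=G^2/(1+\cos\phi)$ and $dt=|q|^2d\phi/G$. So the integral of the multipole of $Y$ is
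\[
G^{1-2l}\int_{-\pi}^{\pi}Y(\mathbf e\cos\phi+\mathbf e'\sin\phi)(1+\cos\phi)^{l-1}d\phi .
\]
Since $Y$ is harmonic, this equals $-\pi G^{-3}Y(\nu)$ for $l=2$, and $-\frac\pi2G^{-5}\,dY(\nu)\mathbf e$ for $l=3$.

Let $\iota$ and $\varphi$ be the colatitude and longitude of $\nu$. Up to constants, $f_1,f_2,f_3$ are $G^{-3}(2-3\sin^2\iota)$ and the two components of $G^{-3}\sin^2\iota\,e^{2i\varphi}$. At $\iota=\pi/4$ they are local coordinates on the space of $(G,\nu)$. Their $1$-jets thus span the three-dimensional common kernel of the forms $\partial_gf$ and $G\partial_Gf+3f$, where $\partial_G$ is taken at fixed $\nu$ and $\mathbf e$.

For $l=3$, these two forms are nonzero multiples of $dY(\nu)\mathbf e'$ and $dY(\nu)\mathbf e$. On the unit sphere, $Y_4=5q_3^3-3q_3$ and $Y_6=2q_1q_2q_3$. Their differentials at $(1,0,1)/\sqrt2$ are independent, which gives the remaining two dimensions.
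\end{proof}

\subsection{Controllability of jets}
Now let $v$ depend on a slow time $\sigma$, piecewise continuously and within a bounded subset of $C_c^\infty$. A $k$-jet at $\zeta_0$ is \emph{attained} if it is the jet of the flow of \eqref{eq:limit} for some such control. It is \emph{regularly attained} if the control belongs to a finite-dimensional family $v_\theta$ of fixed duration, bounded and $L^1$-continuous in $\theta$, for which the map from $\theta$ to the manifold of symplectic $k$-jets is a submersion.

\begin{prop}\label{prop:jets}
For every $k\ge1$, the $k$-jet of the identity is regularly attained.
\end{prop}

\begin{proof}
Let $\mathcal G_k$ be the group of symplectic $k$-jets fixing $\zeta_0$. Let $S\subset\mathcal G_k$ be the semigroup of attained jets, and $S^\circ$ the set of regularly attained ones. Then $S^\circ$ is open and $SS^\circ S\subset S^\circ$. We prove that $S^\circ=\mathcal G_k$.

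\emph{First step: $S^\circ$ is not empty.} Consider the iterated brackets of $y^2$ and the functions $v(x)f_j(w)$ that involve at least one of the latter. For $f$ in the span of the $f_j$ we have, up to constants,
\[
\{y^2,a(x)f\}=ya'f,\qquad \{ya'f,b(x)f^m\}=a'b'f^{m+1}.
\]
By polarization, near any given $x$ these brackets span all the products $b(x)\Pi(f_1,\dots,f_6)$, with $\Pi$ a polynomial without constant term. By Lemma~\ref{lem:span}, $(f_j)$ is an immersion that avoids the origin. So we obtain every finite jet in $(x,w)$. Further brackets with $y^2$ give every finite jet in $(x,y,w)$.

Thus the system induced on jets, with time added as a variable, satisfies the hypothesis of Theorem~\ref{thm:control}(1). Restricting to a fixed total time, we see that some jet with target near $\zeta_0$ is regularly attained. By Lemma~\ref{lem:span}, the values of $\partial_x\mathcal L_v$ and $\partial_w\mathcal L_v$ at a point can be prescribed freely. Hence every smooth path with $y=-dx/d\sigma$ is a trajectory, and we can steer that target back to $\zeta_0$.

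\emph{Second step: $k=1$.} Take combinations $F_0,\dots,F_4$ of the $f_j$ whose $1$-jets at $w_0$ are $1$ and the coordinates of $w-w_0$. Near $x=0$ we can use the Hamiltonians
\[
-\tfrac12y^2-\tfrac12(1+a_0)x^2F_0+x\sum_{i=1}^4a_iF_i ,\qquad a_0,\dots,a_4\in\R .
\]
They fix $\zeta_0$. Their linearization is a control system on $\mathrm{Sp}(6,\R)$ with the periodic drift $-(x^2+y^2)/2$. The forms $x^2$, $y^2$ and $x(w-w_0)_i$ generate all quadratic forms under brackets. By Theorem~\ref{thm:control}(2), $S=\mathcal G_1$, and hence $S^\circ=\mathcal G_1$.

\emph{Third step: induction.} We use an argument from the theory of Lie semigroups \cite{HHL}. Let $k\ge2$, and suppose that $S$ projects onto $\mathcal G_{k-1}$. The kernel $A$ of the projection is the additive group of homogeneous Hamiltonians of degree $k+1$. The open set $S^\circ\cap A$ is not empty. So the closed convex cone $\Gamma$ generated by $S\cap A$ has interior points. We claim that $\Gamma=A$.

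If $k=2$, take $g\in S$ with linear part $-\id$. For $a\in S\cap A$ we have $ga^mg=-ma+g^2\in S\cap A$. Letting $m\to\infty$ gives $-\Gamma\subset\Gamma$, and so $\Gamma=A$.

If $k>2$, take $g,h\in S$ tangent to the identity, with arbitrary leading Hamiltonians of degrees $3$ and $k$. Take $g',h'\in S$ with $gg',hh'\in A$. The group $A$ is central among the jets tangent to the identity, so
\[
g^mh^mg'^mh'^m=m^2[g,h]+m(gg'+hh').
\]
Hence $\Gamma$ contains the commutator $[g,h]$, which up to sign is the Poisson bracket of the two leading Hamiltonians. These brackets occur with both signs, and they include the $(k+1)$-th powers of all linear forms. Again $\Gamma=A$.

Let $S^\circ\cap A$ contain the ball of center $a$ and radius $\delta$. Then it contains the ball of center $ma$ and radius $m\delta$. Choose $m$ and $b\in S\cap A$ with $|b+ma|<m\delta$. Then $S^\circ\cap A$ contains a neighborhood of $0$. Being a semigroup, it is all of $A$, and so $S^\circ=\mathcal G_k$.
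\end{proof}

\section{Construction of the blocks}\label{sec:blocks}

Here we prove Theorem~\ref{thm:blocks}. We first work with $\HH_u$, for given $k\ge r$ and $K$.

\subsection{One operation}
Let $v_\theta$ be a family, of duration $\sigma_*$, that regularly attains the $k$-jet of the identity. An \emph{operation} at level $n$ consists of $\lfloor\sigma_*/\varepsilon\rfloor$ revolutions. During the $i$-th one we use in \eqref{eq:u} the average of $v_\theta$ over $[i\varepsilon,(i+1)\varepsilon]$. Let $\Phi_\theta$ be the resulting flow map.

By Lemma~\ref{lem:pass} and the convergence of Euler's method, $\kappa_n^{-1}\Phi_\theta\kappa_n$ converges to the flow of \eqref{eq:limit}. The convergence holds near $\zeta_0$, with all derivatives, uniformly in $\theta$. If $|n'-n|\le n^{-14}$, then \eqref{eq:chart} gives $\kappa_{n'}^{-1}\kappa_n=\id+\OO(1/n)$. So the symplectic maps
\[
\Psi_\theta=\zeta_0+\frac{n'}n\big(\kappa_{n'}^{-1}\Phi_\theta\kappa_n-\zeta_0\big)
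\]
have the same limit. Their $k$-jets at $\zeta_0$ are continuous in $\theta$. By Brouwer's theorem, for large $n$ these jets cover a fixed neighborhood of the jet of the identity. Moreover,
\begin{equation}\label{eq:scale}
\chi_{n'}^{-1}\Phi_\theta\chi_n(Z)=n\big(\Psi_\theta(\zeta_0+Z/n)-\zeta_0\big).
\end{equation}
The derivatives of $\Psi_\theta$ are uniformly bounded. Hence its $k$-jet determines \eqref{eq:scale} up to $\OO(n^{-k})$, in $C^r$ on any fixed ball.

\subsection{Many operations}
For (1), we go from level $n$ to level $2n$ or $n/2$ in $\OO(n^{15})$ operations, each with the jet of the identity. Their composition is $\id+\OO(n^{15-k})$. We take $k\ge17$.

For (2), Lemma~\ref{lem:shear} allows us to replace $F$ by a finite composition of shears. Let $S^t$ be the flow of one of them, with Hamiltonian of degree $m$, and put $N=\lceil n^m\rceil$. In the variable $\zeta$, the map $S^{1/N}$ is a polynomial of degree at most $\max(1,m-1)$ that tends to the identity. So, if $k\ge m+2$, one operation realizes $S^{1/N}$ up to $\OO(n^{-k})$. The maps $S^t$, $|t|\le1$, are uniformly bounded with their derivatives on bounded sets. The errors therefore add linearly, and $N$ operations give $S^1+\OO(n^{m-k})$. We treat the shears one after another, with a common $k$.

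In both cases we obtain a continuous control $u=\OO(1/n)$ on some interval $[0,T]$. Its error is $\OO(n^{-2})$, and it remains so if each operation is perturbed by $\OO(n^{-k})$.

\subsection{Passing to the true system}
Apply Theorem~\ref{thm:prog} to $u$. We obtain $\lambda$ and a gauge $\exp f(t)$. By \eqref{eq:gauge}, both $f$ and $\dot f$ are bounded independently of $n$.

The orbits considered above lie well inside the region
\[
|q|\ge10^{-3}n^4,\qquad |p|\le10^3n^{-2}.
\]
In this region, an element of $\nn$ of weight $m$ is $\OO(n^{-2m})$, with all its derivatives in the variables $(q/n^4,n^2p)$. In these variables, the time-one map of $f(t)$ is $\id+\OO(n^{-14})$. By Taylor's formula for the Lie series and for the multipole expansion, this map transforms $H_\lambda$ into $\HH_u+\OO(n^{-2K})$, with all derivatives.

During each revolution, pull the remainder back by the flow of $\HH_u$. By the last part of Lemma~\ref{lem:pass}, it changes the revolution, and hence each operation, by $\OO(n^{N_r'-2K})$ in $C^r$. The exponent $N_r'$ does not depend on $K$. We choose $K$ so that $2K\ge N_r'+k$, and then take $n$ large.

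The change of variables enters the transfer map only at the times $0$ and $T$, where it is negligible by \eqref{eq:apo}. The true orbits stay in the region above, so they satisfy $|q|\ge n^3$. \qed

\section{Proof of the main result}\label{sec:end}

\subsection{The effect of gluing}

\begin{lem}\label{lem:robust}
Let $D\subset\R^6$ be open and bounded, and let $T\le\infty$. Suppose that during $[0,T)$ the orbits of $H_\lambda$ from $\chi_n(D)$ stay in $|q|\ge\rho_0$, and that for each $\rho$ they spend a time at most $\tau(\rho)$ in $|q|\le\rho$. Suppose also that $\dist(\lambda'_t,\lambda_t)\le Ce^{-\beta t}$ on $[0,T)$. Then, on any compact subset of $D$ and for large $n$,
\[
\Phi^t_{\lambda'}\chi_n=\Phi^t_\lambda\chi_n\circ\mathcal E_t,\qquad \mathcal E_t=\id+\OO(1/n)\text{ in every }C^r.
\]
The constants depend only on $r$, $C$, $\tau$ and the sets. If $T=\infty$, then $\mathcal E_t$ converges as $t\to\infty$. The same holds with time reversed.
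\end{lem}

\begin{proof}
The map $\mathcal E_t$ is the flow of the Hamiltonian $(H_{\lambda'}-H_\lambda)\circ\Phi_\lambda^t\chi_n$. For $t\le n$, this Hamiltonian is $\OO(n^{-102})$ by \eqref{eq:apo} and \eqref{eq:gap}.

In the norm $\eta|\delta q|+|\delta p|$, the variational equation expands at a rate at most $\eta+\OO(|q|^{-3}/\eta)$. The higher derivatives of the vector field are bounded. Take $\eta$ small and then $\rho$ large. For any given $\beta'>0$, we find that the derivatives of $\Phi_\lambda^t\chi_n$ up to order $r+1$ are bounded by a power of $n$ times $e^{\beta't}$.

Hence the $C^{r+1}$ norm of the Hamiltonian is bounded by a power of $n$ times $e^{-\beta t/2}$. We use this bound for $t\ge n$. The integral of the norm over all times is $\OO(1/n)$, which proves the lemma.
\end{proof}

From now on we glue at level $n$ with $\alpha=n^{-2}$. The segments that we use have transfer maps converging in $C^\infty$ to embeddings as $n\to\infty$, and they have a common bound $\tau$. In view of \eqref{eq:glue}, we apply Lemma~\ref{lem:robust} forward on the first half of a segment and backward on the second half. The gaps and rotations are covered by \eqref{eq:gap}. This has two consequences, on compact subsets of the domain:
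\begin{itemize}
\item along a glued segment, the flow is $R_a\Phi^t_\lambda\chi_n\circ(\id+\OO(1/n))$;
\item gluing changes each transfer map by $\OO(1/n)$ in every $C^r$ norm.
\end{itemize}

\subsection{From infinity to infinity}
Put $n_i=2^in_0$ and $\chi=\chi_{n_0}$.

\begin{defn}
A state $\lambda\in\Lambda$ is \emph{admissible on $B_b$} if the following two conditions hold. First, the orbits from $\chi(B_b)$ stay in $|q|\ge\rho_0$ and tend uniformly to infinity as $t\to\pm\infty$. Second, there are times $t_i^\pm\to\pm\infty$ such that the maps
\[
\Omega_i^\pm=\chi_{n_i}^{-1}\circ\Phi_\lambda^{t_i^\pm}\circ\chi
\]
converge in $C^\infty(B_b)$ to embeddings $\Omega^\pm$.
\end{defn}

If $n_0$ is large, there is a state admissible on $B_{b_0+1}$. Indeed, Theorem~\ref{thm:blocks}(1) and a diagonal choice give blocks on $B_{b_0+3}$ from $n_i$ to $n_{i+1}$, and from $n_{i+1}$ to $n_i$. Their transfer maps are within $1/n_i$ of the identity in $C^{r_i}$, where $r_i\ge2$ and $r_i\to\infty$. Glue the ascending blocks in the future and the descending ones in the past. The errors are summable in every $C^r$ norm, and their sum in $C^1$ is $\OO(1/n_0)$. So the compositions stay in the domain of the blocks and converge to embeddings.

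\begin{lem}\label{lem:return}
Let $\lambda$ be admissible on $B_b$, let $b_0<b'<b$, and let $F\in\Ham(B_{b_0})$. There are states $\lambda^i$, admissible on $B_{b'}$, and times $t_i\to+\infty$ such that
\[
\lambda^i_0\to\lambda_0,\qquad\lambda^i_{t_i}\to\lambda_0,\qquad \chi^{-1}\Phi^{t_i}_{\lambda^i}\chi\to F\ \text{ in }C^\infty(B_{b'}).
\]
At some time between $0$ and $t_i$, all orbits from $\chi(B_{b'})$ satisfy $|q|\ge n_i$. The same statement holds with $t_i\to-\infty$.
\end{lem}

\begin{proof}
After decreasing $b$ slightly, Lemma~\ref{lem:shear} extends $\Omega^\pm$ to elements of $\Ham(\R^6)$. By Theorem~\ref{thm:blocks}(2), there are blocks from level $n_i$ to itself whose transfer maps converge in $C^\infty$, on a large ball, to
\[
\widehat F=\Omega^-\circ F\circ(\Omega^+)^{-1}.
\]
We obtain $\lambda^i$ by gluing, in this order:
\begin{enumerate}
\item the orbit of $\lambda$ on $(-\infty,t_i^+]$;
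\item the block just chosen;
\item a second copy of the orbit of $\lambda$, on $[t_i^-,t_i^+]$;
\item the ascending blocks from level $n_i$ on.
\end{enumerate}
Let $t_i$ correspond to time $0$ in the second copy. The two convergences of states follow from \eqref{eq:glue}.

Apply Lemma~\ref{lem:robust} backward from $t_i^+$. It shows that the flow from time $0$ to the end of the first piece is $\Omega^++o(1)$ in the charts, and that the backward conditions of admissibility persist. At that moment the ball is at level $n_i$. After the second piece, the flow is $\Omega^-F+o(1)$. Since $F$ preserves $B_{b'}$, the image lies in a compact subset of $\Omega^-(B_b)$. It therefore follows the third piece. The flow is $F+o(1)$ at time $t_i$, and $\Omega^+F+o(1)$ at the end of that piece. The errors in the fourth piece are summable, with sum $o(1)$. So $\lambda^i$ is admissible for large $i$.

For negative times we glue into the past, using $\Omega^-F^{-1}(\Omega^+)^{-1}$ and the descending blocks.
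\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose a $C^\infty$-dense sequence $(F_j)$ in $\Ham(B_{b_0})$ in which every term occurs infinitely often. Start with a state admissible on $B_{b_0+1}$. At stage $j$, apply Lemma~\ref{lem:return} to $F_j$, once in each time direction, with radii decreasing but larger than $b_0$.

In each direction we obtain a time $t$, with $|t|>j$, for which the following conditions hold:
\begin{itemize}
\item $\dist(\lambda_t,\lambda_0)<1/j$;
\item $\chi^{-1}\Phi_\lambda^t\chi$ is at distance less than $1/j$ from $F_j$ in $C^j(\overline B_{b_0})$;
\item at some time between $0$ and $t$, all orbits from $\chi(\overline B_{b_0})$ satisfy $|q|>j$.
\end{itemize}
These conditions are open in $\lambda$, and each later application of the lemma can move $\lambda$ as little as we wish. So we can make the states converge to some $\lambda\in\Lambda$ that satisfies all of them. The bound $|q|\ge\rho_0$ passes to the limit.

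The first two conditions give (2). The second also gives $\liminf|q|<\infty$, and the third gives $\limsup|q|=\infty$, in both time directions and for every orbit from the ball. This proves (1). \qed

\appendix
\section{Classical results}\label{app}

Besides the basic theory of hyperbolic sets, we have used the following facts.

\begin{thm}[{\cite[Chapters III.5 and VI]{Mo}}]\label{thm:moser}
Consider the Sitnikov problem with small eccentricity $e>0$. On the section $z=0$, the forward parabolic orbits form a smooth curve, which separates the returning orbits from those that escape with positive speed. This curve meets its mirror image, the backward parabolic curve, transversally at a point $P$ of the symmetry line $\ell\in\pi\Z$.

Given a neighborhood of $P$ and a finite set of sufficiently large integers, the return map has in that neighborhood a hyperbolic set conjugate to the full shift on these integers. The symbol $N$ stands for an excursion of duration $2\pi N+\OO(1)$.
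\end{thm}

\begin{thm}[\cite{Kr,JS}]\label{thm:control}
\leavevmode
\begin{enumerate}
\item Suppose that the Lie algebra generated by a family of smooth vector fields spans every tangent space of an $N$-manifold. For each point $x$ there are fields $X_1,\dots,X_N$ in the family, and arbitrarily small positive times, at which $(t_1,\dots,t_N)\mapsto e^{t_NX_N}\cdots e^{t_1X_1}x$ is a local diffeomorphism.
\item Suppose that $A,B_1,\dots,B_m$ generate the Lie algebra of a connected Lie group, and that $t\mapsto\exp tA$ is periodic. Then every element is reached from the identity by $\dot g=(A+\sum a_iB_i)g$, with real piecewise constant controls $a_i$.
\end{enumerate}
\end{thm}

A \emph{shear} is the time-one map of a Hamiltonian $c\,l(Z)^m$, with $l$ a linear form. Its flow is $Z\mapsto Z+t\,l(Z)^{m-1}\mathbf v$, for a constant vector $\mathbf v$. The next lemma is well known; its second part is the principle behind \cite{Fo,Tu}.

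\begin{lem}\label{lem:shear}
A symplectic embedding in $\R^6$ of a neighborhood of a closed ball agrees on that ball with an element of $\Ham(\R^6)$. Every element of $\Ham(\R^6)$ is a $C^\infty$ limit, on compact sets, of finite compositions of shears.
\end{lem}

\begin{proof}
The maps $t^{-1}(F(tZ)-F(0))$ join an embedding $F$, up to a translation, to a linear symplectic map, and hence to the inclusion. On a ball this isotopy is Hamiltonian, and we cut off its Hamiltonian.

For the second assertion, approximate the generating Hamiltonian by one that is polynomial in space and piecewise constant in time. Every polynomial is a linear combination of powers of linear forms, so the Lie--Trotter formula gives the result.
\end{proof}

\end{document}
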